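# A proof of the thermodynamic Bethe ansatz for the Heisenberg and Hubbard chains at all temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equations of Gaudin and Takahashi (1971) give the exact free energy of the spin-½ Heisenberg chain, for anisotropy $|\Delta|\ge1$, at every temperature and field. We prove the same for Takahashi's equations (1972) for the Hubbard chain, at every coupling, temperature, field and chemical potential. No string hypothesis is used. We deduce the conformal low-temperature law, with central charge one, for the isotropic antiferromagnet and the half-filled Hubbard chain.

## 1. Introduction

### 1.1 The problem and earlier results

Gaudin [G] and Takahashi [T1, T2] derived integral equations for the free energies of these chains. The equations are known as the thermodynamic Bethe ansatz (TBA). Their derivation assumes the string hypothesis, which is false as a literal description of the spectrum (see the discussion in [GGKS]). To my knowledge, the best previous results are the following.

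- Dorlas, Lewis and Pulé [DLP] proved the TBA for the repulsive Bose gas, which has no strings.
- For the XXZ chain, Göhmann, Goomanee, Kozlowski and Suzuki [GGKS] proved the nonlinear integral equation of Klümper and Destri–de Vega at **sufficiently high temperature**.
- Faulmann, Göhmann and Kozlowski [FGK] obtained the low-temperature law for $|\Delta|<1$ in a nonzero field, **conditionally on two conjectures**.
- Kato and Wadati [KW] derived the fugacity series of the XXX chain from the Bethe equations and found agreement with the TBA series.
- For the Hubbard chain, Lieb and Wu [LW] and Goldbaum [Go] treated the **ground state**. At positive temperature the TBA has been checked numerically and against series expansions [D, TS].
- Hilfiker and Runkel [HR] proved existence and uniqueness for a class of TBA systems with finitely many components.

### 1.2 Results

Let $\|\cdot\|$ be the supremum norm and $C_b$ the space of bounded continuous real functions on $\mathbb R$. Put
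$$\ell(v)=\log(1+e^v),\qquad s(x)=\frac1{4\cosh(\pi x/2)},\qquad a_n(x)=\frac{n}{\pi(x^2+n^2)} .$$
Then $\int s=\frac12$ and $s*(a_{n-1}+a_{n+1})=a_n$, where $a_0=\delta$. For $d\in C_b$ and $b\ge0$, the Gaudin–Takahashi system for $v_1,v_2,\ldots\in C_b$ is
$$v_1=d+s*\ell(v_2),\qquad v_n=s*\big(\ell(v_{n-1})+\ell(v_{n+1})\big)\ \ (n\ge2),\qquad \|v_n/n-b\|\to0. \tag{1}$$
We show in §2 that it has exactly one solution, denoted $V(d,b)$.

**The Heisenberg chain.** On a ring of $L$ sites let
$$H=J\sum_j\Big(S^x_jS^x_{j+1}+S^y_jS^y_{j+1}+\Delta\big(S^z_jS^z_{j+1}-\tfrac14\big)\Big),\qquad p=\lim_{L\to\infty}\frac1L\log\operatorname{Tr}e^{-\beta H+b\sum_jS_j^z},$$
with $J\ne0$ and $\Delta=\cosh\eta\ge1$. Put $\tilde J=J\sinh\eta/\eta$ and $\nu_0=2\pi\tilde J\sum_{k\in\mathbb Z}\delta_{2\pi k/\eta}$. For $\eta=0$ this means $\tilde J=J$ and $\nu_0=2\pi J\delta_0$. Let $e_0=-(s*a_1*\nu_0)(0)$, which equals $-J\log2$ when $\Delta=1$.

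**Theorem 1.** For all $\beta>0$ and $b\ge0$,
$$p=-\beta e_0+\big(s*\ell(v_1)\big)(0),\qquad v=V(-\beta\,s*\nu_0,\,b).$$

**The Hubbard chain.** For $U=4u>0$ let
$$H=-\sum_{j,\sigma}\big(c^\dagger_{j\sigma}c_{j+1,\sigma}+\text{h.c.}\big)+U\sum_j(n_{j\uparrow}-\tfrac12)(n_{j\downarrow}-\tfrac12),$$
$$p=\lim_{L\to\infty}\frac1L\log\operatorname{Tr}\exp\Big(-\beta H+\tfrac b2(N_\uparrow-N_\downarrow)+\tfrac{\bar b}2(L-N_\uparrow-N_\downarrow)\Big).$$
On $I=[-1/u,1/u]$ put $\omega_0(x)=2\sqrt{1-u^2x^2}$ and $\varpi=2u/(\pi\omega_0)$, and extend both by zero. Define
$$G=2u+2\,s*a_1*\omega_0,\qquad R(\chi)=\ell(\chi+\beta\omega_0)-\ell(\chi-\beta\omega_0).$$
Note that $R(\chi)+R(-\chi)=2\beta\omega_0$. Takahashi's equations are
$$v=V\big(-s*R(\chi),\,b\big),\qquad \bar v=V\big(s*R(-\chi),\,\bar b\big),\qquad \chi=\beta G+s*\big(\ell(v_1)-\ell(\bar v_1)\big). \tag{2}$$
His unknowns are $\eta_n=e^{v_n}$, $\eta_n'=e^{\bar v_n}$ and $\zeta(k)=e^{-\chi-2\beta\cos k}$.

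Write $\langle\cdot\rangle$ for the mean over $k\in[-\pi,\pi]$, with functions of $x$ evaluated at $x=\sin k/u$. Put
$$\varrho(k)=1+\frac{2\pi\cos k}{u}\,(s*a_1*\varpi)\Big(\frac{\sin k}u\Big),\qquad e_{\rm LW}=u-\langle G\rangle=-u-4\int_0^\infty\frac{J_0(t)J_1(t)}{t(1+e^{2ut})}\,dt .$$

**Theorem 2.** For all $U>0$, $\beta>0$ and $b,\bar b\ge0$, the system (2) has exactly one solution with $\chi\in C_b$, and
$$p=-\beta e_{\rm LW}+\big\langle\, s*\ell(v_1)+\varrho\,\ell(-\chi-2\beta\cos k)\,\big\rangle. \tag{3}$$

Negative $b$, $\bar b$ or $U$, and $\Delta\le-1$, reduce to these cases by the usual spin-flip, particle–hole and sublattice transformations. The range $|\Delta|<1$ has a different TBA and is not treated here.

**Theorem 3.** Let $f(T)=-Tp$ at $\beta=1/T$ and $b=\bar b=0$.

(a) For the Heisenberg chain with $\Delta=1$ and $J>0$,
$$f(T)=-J\log2-\frac{T^2}{3J}+o(T^2).$$

(b) For the Hubbard chain with any $U>0$,
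$$f(T)=e_{\rm LW}-\frac{\pi T^2}{6v_s}+o(T^2),\qquad v_s=\frac{2I_1(2\pi/U)}{I_0(2\pi/U)},$$
where $I_0,I_1$ are modified Bessel functions.

(c) The Hubbard ground-state energy per site $\mathcal E(n)$ at density $n$ satisfies
$$\mathcal E'(1+)-\mathcal E'(1-)=\frac{16}U\int_1^\infty\frac{\sqrt{y^2-1}}{\sinh(2\pi y/U)}\,dy>0 .$$

Theorems 1, 2 and 3(a,b) are the new results. Parts (a) and (b) are the $c=1$ law predicted by Affleck and by Blöte, Cardy and Nightingale. The constants $e_0$ and $e_{\rm LW}$ are known. Part (c) is the Mott gap of [LW], obtained here without any information on the ground-state Bethe roots.

### 1.3 Method and credit

The starting idea is Kozlowski's [K]. He treats a sum over interacting Bethe states, one Taylor coefficient at a time, as a free-fermion sum with state-dependent shifts. Multidimensional Lagrange inversion then replaces the shifts by the solution of an integral equation. In [K], which concerns correlations of the Bose gas, the reduction to such a sum and the convergence of the result are conjectured.

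For partition functions both steps can be proved. Taylor coefficients of order less than $L$ do not depend on a boundary twist. At a very large imaginary twist, every eigenstate is a small deformation of a free-fermion state, and there are no strings (§3). Lagrange inversion gives a contour equation at small fugacity (§4). Exact identities turn it into the TBA (§§5–7), and analyticity extends the result to all parameters.

Several tools come from elsewhere. Sending the twist to zero is a device of Tarasov and Varchenko. Tree expansions of Gaudin determinants appear in [KW, KSV]. Section 5 uses the T-system of Kirillov–Reshetikhin and Klümper–Pearce, in the way Kuniba, Sakai and Suzuki used it for the quantum transfer matrix. Other finite reformulations of the Hubbard thermodynamics were found by Jüttner, Klümper and Suzuki and in [CCMT]. Section 8 makes the classical dilogarithm argument rigorous.

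We use the coordinate Bethe wave functions (recalled in §3), the matrix-tree theorem, and two further results.

**(A)** (Araki [A].) The pressure of a translation-invariant, finite-range quantum spin chain is real analytic in the coupling constants. This covers the Hubbard chain by the Jordan–Wigner transformation.

**(KP)** (Kotecký–Preiss [KP].) Consider a translation-invariant hard-core gas of intervals on a ring, with holomorphic activities bounded by $\varepsilon^{\text{length}}$ for a small constant $\varepsilon$. Then $L^{-1}$ times the logarithm of its partition function is holomorphic and converges uniformly as $L\to\infty$.

## 2. The TBA equations are well posed

We use one elementary fact repeatedly. If $2m_n\le m_{n-1}+m_{n+1}$ for all $n\ge1$ and $\limsup m_n/n\le c$, then
$$m_n\le m_0+cn, \tag{4}$$
because the increments increase and cannot exceed $c$.

**Proposition 4.** System (1) has exactly one solution. If $v=V(d,b)$ and $\tilde v=V(\tilde d,\tilde b)$, then
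$$v_n-\tilde v_n\le2\|(d-\tilde d)_+\|+n(b-\tilde b)_+ . \tag{5}$$
The map $(d,b)\mapsto v_1$ is real analytic on $C_b\times(0,\infty)$. If $d$ is even and nondecreasing in $|x|$, so is every $v_n$.

*Proof.* The function $\ell$ is increasing and 1-Lipschitz. So (4) applies to $m_n=\|(v_n-\tilde v_n)_+\|$ with $m_0=2\|(d-\tilde d)_+\|$. This gives (5), and hence uniqueness.

For $d=0$ there is a constant solution $v^0$, given by
$$\ell(v_n^0)=2\log\frac{\sinh((n+1)b/2)}{\sinh(b/2)}, \tag{6}$$
read as $2\log(n+1)$ when $b=0$. For general $d$, the sequence $v^0-2\|d\|$ is a subsolution and $v^0+2\|d\|$ is a supersolution. Iteration from the subsolution increases to a solution, which is continuous by the equation. Convolution with $s$ preserves the class of even functions nondecreasing in $|x|$, so the iteration also proves the last assertion.

Now let $b>0$ and write $v_n=nb+f_n$, with $f\in X=\ell^\infty(\mathbb N;C_b)$. Define $(Pf)_n=s*(f_{n-1}+f_{n+1})$ with $f_0=0$. By (4), $1-P$ is injective on $X$. Comparison with simple random walk killed at $0$ shows that $\mathcal G=\sum_{k\ge0}P^k$ satisfies $\|\mathcal Gf\|_X\le2\sum_nn\|f_n\|$. Thus (1) is equivalent to
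$$f=\mathcal G\big(d\,\delta_{n1}+P\,\Gamma(f,b)\big),\qquad \Gamma(f,b)_n=\log(1+e^{-nb-f_n}).$$
The right side is real analytic in $(f,d,b)$, because $\Gamma_n$ decays exponentially in $n$, uniformly on complex neighbourhoods. The linearization of the equation is $1+\mathcal GP\vartheta$, where $\vartheta_n=1/(1+e^{v_n})\in(0,1)$.

Suppose $(1+t\mathcal GP\vartheta)f=g$ with $0\le t\le1$. Then $r=f-g$ satisfies $r=P\big((1-t\vartheta)r-t\vartheta g\big)$. Apply (4) to $m_n=\max(\|r_n\|,\|g\|_X)$ with $m_0=\|g\|_X$. We get $\|f\|_X\le2\|g\|_X$, uniformly in $t$. By the method of continuity the linearization is invertible. The analytic implicit function theorem and uniqueness finish the proof. ∎

We have $0\le\partial_\chi R\le\tanh\beta$. By (5), the map $\chi\mapsto\beta G+s*(\ell(v_1)-\ell(\bar v_1))$ defined by (2) is therefore a contraction of $C_b$ with constant $\tanh\beta$. So (2) has exactly one solution. It is continuous in the parameters, and by the implicit function theorem it is analytic for $\beta,b,\bar b>0$.

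By (A), both sides of the formulas in Theorems 1 and 2 are real analytic for positive parameters. They are also continuous up to $b=0$ and $\bar b=0$. **It therefore suffices to prove each formula on some nonempty open set of positive parameters.**

## 3. The spectrum at large imaginary twist

We describe each model by particles with species $\sigma$, fugacity $z_\sigma$, momentum variable $\xi=e^{ik}$, rapidity $\lambda$, energy $\epsilon$ and scattering phases $\theta_{\sigma\sigma'}$. With $H_0$ as specified below, put
$$\Xi_L=\operatorname{Tr}\Big(e^{-\beta H_0}\prod_\sigma z_\sigma^{N_\sigma}\Big),\qquad \mathfrak p=\lim_{L\to\infty} L^{-1}\log\Xi_L .$$
From now on $f^{[n]}(x)=f(x+in)$.

**Heisenberg.** There is one species, the down spins. Here $H_0=H$, $z_1=e^{-b}$ and $p=b/2+\mathfrak p$. Let $\mathsf S(x)=\sin(\eta x/2)$, or $\mathsf S(x)=x$ if $\eta=0$, and let $\mathrm{ct}=\mathsf S'/\mathsf S$. Near $\xi=\lambda=0$ set
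$$\xi=\frac{\mathsf S(\lambda)}{\mathsf S(\lambda+2i)},\qquad \epsilon=\tfrac J2(\xi+\xi^{-1})-J\Delta=i\tilde J\big(\mathrm{ct}-\mathrm{ct}^{[2]}\big)(\lambda),$$
$$\theta_{11}(\lambda-\lambda')=\log\frac{1+\xi\xi'-2\Delta\xi'}{1+\xi\xi'-2\Delta\xi}=\log\frac{\mathsf S(2i+\lambda-\lambda')}{\mathsf S(2i-\lambda+\lambda')}.$$

**Hubbard.** The species are $1={\uparrow}$ and $2={\downarrow}$. Let $H_0$ be $H$ with the interaction replaced by $U\sum_j n_{j\uparrow}n_{j\downarrow}$. Then
$$z_{1,2}=e^{2\beta u-\bar b/2\pm b/2},\qquad p=-\beta u+\bar b/2+\mathfrak p .$$
For $0<|\xi|<1$ set
$$\lambda=\frac{\xi-\xi^{-1}}{2iu},\qquad \epsilon=-\xi-\xi^{-1},\qquad \theta_{12}(x)=-\theta_{21}(-x)=\log\Big(1-\frac{2i}x\Big),\qquad \theta_{11}=\theta_{22}=0.$$

In both models, given species $\sigma_a$ and multiplicities $m_a\ge1$ for $a=1,\dots,r$, consider
$$\zeta_a=\xi_a\exp\Big(\frac1L\sum_{c\ne a}m_c\,\theta_{\sigma_a\sigma_c}(\lambda_a-\lambda_c)\Big). \tag{7}$$
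Let $\rho\to0$ with $L$ and all other data fixed. Let $\Omega_t$ be the polyannulus $\rho^{\sigma_a+t}\le|\xi_a|\le\rho^{\sigma_a-t}$. On $\Omega_{1/3}$ the phases are holomorphic and $O(\rho^{2/3})$. By Cauchy's estimates and the contraction principle, for each $\zeta\in\Omega_{1/4}$ equation (7) has a unique solution $\xi(\zeta)$ with $|\log(\xi_a/\zeta_a)|\le1$. It is holomorphic in $\zeta$.

On $\Omega_0$ the phases are $O(\rho)$ for Heisenberg and $O(\rho^2)$ for Hubbard. In both cases
$$\xi_a^{-1}=\zeta_a^{-1}+O(1)\qquad(\zeta\in\Omega_0). \tag{8}$$

Let $H_\kappa$ be $H_0$ with the following boundary condition: moving a particle of species $\sigma$ by $L$ sites multiplies the wave function by $\kappa_\sigma$. Then in every particle-number sector
$$\operatorname{Tr}H_\kappa^k=\operatorname{Tr}H_0^k\qquad(k<L). \tag{9}$$
Indeed, a closed sequence of hops carries the same net flux of each species across every bond. If it has fewer than $L$ hops, it misses some bond, so that flux is zero.

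**Proposition 5.** Fix particle numbers $N_\sigma$ with total $N$, and a prime $L>N^2$. Take $\kappa_1=(-1)^{N-1}\rho^L$ for Heisenberg and $\kappa_\sigma=\rho^{\sigma L}$ for Hubbard. For small $\rho$, the eigenvalues of $H_\kappa$ in this sector, with multiplicity, are
$$\sum_{a=1}^N\epsilon(\xi_a(\zeta))+O(\rho^{L-2}).$$
Here all $m_a=1$, and $\zeta$ runs over the choices, for each $\sigma$, of a set of $N_\sigma$ distinct roots of $\zeta^L=\rho^{\sigma L}$.

*Proof.* For each choice we construct a solution of the eigenvalue equation. For $x_1<\dots<x_N$ it has the form
$$\psi=\sum_{P\in S_N}\operatorname{sgn}(P)\,A_P\prod_j\xi_{Pj}^{x_j}.$$

*Heisenberg.* Bethe's amplitudes $A_P=\prod_{j<k}(1+\xi_{Pj}\xi_{Pk}-2\Delta\xi_{Pj})$ give a solution with energy $\sum_j\epsilon(\xi_j)$, provided that
$$\xi_j^L=\kappa_1\prod_{k\ne j}\big(-e^{-\theta_{11}(\lambda_j-\lambda_k)}\big).$$
This holds for $\xi=\xi(\zeta)$. Moreover $A_{\rm id}\to1$.

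*Hubbard.* Let $M=N_2$ and $e_j(\mu)=(\mu-\lambda_j-i)/(\mu-\lambda_j+i)$. If the down spins occupy places $n_1<\dots<n_M$ in the ordered list of electrons, put
$$A_P=\sum_{\pi\in S_M}\ \prod_{l<m}\frac{\mu_{\pi l}-\mu_{\pi m}-2i}{\mu_{\pi l}-\mu_{\pi m}}\ \prod_{l}\frac{\prod_{j<n_l}e_{Pj}(\mu_{\pi l})}{\mu_{\pi l}-\lambda_{Pn_l}+i}.$$
This is the Lieb–Wu wave function in Woynarovich's form [D, §II.A and Appendices A, B]. Taken on $x_1\le\dots\le x_N$ and extended antisymmetrically, it solves the Schrödinger equation on $\mathbb Z$ with energy $\sum_j\epsilon(\xi_j)$, for any complex parameters with nonzero denominators.

Move the first electron to the end of the list and compare terms. The twisted boundary condition holds if
$$\xi_j^L=\kappa_1\prod_le_j(\mu_l),\qquad \prod_je_j(\mu_l)=\frac{\kappa_2}{\kappa_1}\prod_{m\ne l}\frac{\mu_l-\mu_m-2i}{\mu_l-\mu_m+2i}. \tag{10}$$
An up spin needs only the first equation. For a down spin, one also permutes $\pi$ cyclically and uses the second.

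Label the momenta of species 2 by $l=1,\dots,M$. Put $\mu_l=\lambda_l+i+\delta_l$ and
$$Y_l=\prod_{m\ne l}\frac{\mu_l-\mu_m-2i}{\mu_l-\mu_m+2i}\ \prod_{j\ne l}e_j(\mu_l)^{-1}.$$
Then (10) is equivalent to
$$\xi_j^L=\rho^L\prod_le_j(\mu_l)\ \ (j>M),\qquad \xi_l^L=\rho^{2L}\,Y_l\prod_{m\ne l}e_l(\mu_m),\qquad \delta_l=\rho^L(\delta_l+2i)Y_l .$$
On the polydisc $|\log(\xi_j/\zeta_j)|\le1/L$, $|\delta_l|\le1$, the differences of the $\lambda_j$ are at least of order $1/\rho$. So all the products displayed are holomorphic and equal to $1+O(\rho)$. After taking $L$-th roots, the contraction principle gives a solution, with $\delta_l=O(\rho^L)$.

At $\delta=0$ the factors between two particles of species 2 cancel, and the first two equations become (7). Hence the solution satisfies $\xi_j=\xi_j(\zeta)(1+O(\rho^L))$, which gives the stated energy.

For $n_l=l$, the term $\pi={\rm id}$ of $A_{\rm id}$ tends to $(2i)^{-M}$. Every other term contains a factor $e_l(\mu_l)=O(\rho^L)$, and its remaining factors are bounded. So $A_{\rm id}\neq0$ for this order of the spins.

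*Completeness.* The $\xi_j$ are distinct. On the box $(j-1)N<x_j\le jN$, the functions $\prod_j\xi_{Pj}^{x_j}$ are linearly independent by Vandermonde's determinant (compare [Go]). Hence $\psi\ne0$.

By (8), each eigenvalue is a fixed nonzero multiple of $\sum_a\zeta_a^{-1}$, plus $O(1)$. Since $L$ is prime, distinct sets of $L$-th roots of unity of the same size have distinct sums. The two species contribute at the different scales $\rho^{-1}$ and $\rho^{-2}$. We have therefore found $\prod_\sigma\binom L{N_\sigma}$ distinct eigenvalues, and this is the dimension of the sector. ∎

## 4. Lagrange resummation

Let $C_\sigma$ be the image in the $\lambda$-plane of the positively oriented circle $|\xi|=\rho^\sigma$.

**Proposition 6.** Fix a sufficiently small $\rho$. For all sufficiently small $\beta$ and $z_\sigma$, the equations
$$y_\sigma(\lambda)=z_\sigma\exp\Big(-\beta\epsilon(\lambda)+\sum_{\sigma'}\oint_{C_{\sigma'}}\theta'_{\sigma\sigma'}(\lambda-\mu)f_{\sigma'}(\mu)\frac{d\mu}{2\pi i}\Big),\qquad f_\sigma=\log(1+y_\sigma), \tag{11}$$
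for $\lambda\in C_\sigma$, have a unique small solution, and
$$\mathfrak p=\sum_\sigma\oint_{C_\sigma}f_\sigma\,\frac{d\xi}{2\pi i\,\xi}. \tag{12}$$

*Proof.* The implicit function theorem gives a unique small continuous solution. It is $O(|z|)$ and holomorphic in $(\beta,z)$. Let $\mathfrak q$ denote the right side of (12). Fix an order in $(\beta,z)$. We claim that $\Xi_L$ and $e^{L\mathfrak q}$ agree to that order for all large primes $L$.

*Step 1: removing exclusion.* Compute the coefficient of $\beta^k\prod_\sigma z_\sigma^{N_\sigma}$ using (9) and Proposition 5, with $\rho\to0$. Remove the condition that the $\zeta_a$ be distinct by Möbius inversion on set partitions. A block of size $m$ has weight $(-1)^{m-1}(m-1)!$. By uniqueness in (7), equal $\zeta_a$ give equal $\xi_a$. Since $\theta_{\sigma\sigma}(0)=0$, a block acts in (7) as one particle of multiplicity $m$.

*Step 2: Lagrange inversion.* For $r$ blocks we must sum $F=\big(\sum_am_a\epsilon(\xi_a(\zeta))\big)^k$ over all solutions of $\zeta_a^L=\rho^{\sigma_aL}$. The sum selects the Laurent monomials of $F$ whose exponents are all divisible by $L$. Since $F=O(\rho^{-3k})$ on $\Omega_{1/4}$, the nonconstant ones contribute $O(\rho^{L/4-3k})$, which tends to zero for large $L$.

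After the change of variables $\zeta\mapsto\lambda$ and a small deformation of the torus, the constant term contributes
$$L^r\oint F\prod_a\frac{d\zeta_a}{2\pi i\,\zeta_a}=\oint_{\prod_a C_{\sigma_a}}F\,\det\mathcal M\,\prod_a\frac{d\lambda_a}{2\pi i},\qquad \mathcal M_{ac}=L\frac{\partial\log\zeta_a}{\partial\lambda_c}.$$
This integral is independent of small $\rho$ by Cauchy's theorem, and so is the trace (9). Letting $\rho\to0$ therefore gives an exact identity to the chosen order:
$$\Xi_L=\sum_{r\ge0}\frac1{r!}\sum_{(\sigma_a,m_a)}\oint\det\mathcal M\ \prod_{a=1}^r\frac{(-1)^{m_a-1}}{m_a}\big(z_{\sigma_a}e^{-\beta\epsilon(\lambda_a)}\big)^{m_a}\frac{d\lambda_a}{2\pi i}.$$

*Step 3: summation.* Put $K_{ac}=\theta'_{\sigma_a\sigma_c}(\lambda_a-\lambda_c)$, so that $K_{ac}=K_{ca}$. The off-diagonal entries of $\mathcal M$ are $-m_cK_{ac}$, and row $a$ sums to $L\,d\log\xi_a/d\lambda_a$. By the matrix-tree theorem, $\det\mathcal M$ is a sum over rooted forests on $\{1,\dots,r\}$. Each root $a$ has weight $L\,d\log\xi_a/d\lambda_a$. Each edge from a child $a$ to its parent $c$ has weight $m_cK_{ca}$.

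Let $T_{\sigma,m}(\lambda)$ be the exponential generating series of trees with root $(\sigma,m,\lambda)$, without the root's factor $L\,d\log\xi$. Removing the root gives
$$T_{\sigma,m}=\frac{(-1)^{m-1}}m\,y_\sigma^m,$$
where $y_\sigma$ is the exponential in (11), formed with $f_\sigma=\sum_mT_{\sigma,m}$. Summing over $m$ gives $f_\sigma=\log(1+y_\sigma)$. So these are the Taylor series of the solution of (11). A forest is a set of trees, and the claim follows.

*Step 4: convergence.* For complex $|z_\sigma|\le\frac12$, the ratio $\Xi_L/\prod_\sigma(1+z_\sigma)^L$ is the value on $e^{-\beta H_0}$ of a normalized product functional, of norm at most $9$ per site. Expand the exponential and group the terms by the set of bonds that occur. This gives a hard-core gas of intervals. An interval of $k$ bonds has activity at most $9^{k+1}(e^{C|\beta|}-1)^k$.

By (KP), $L^{-1}\log\Xi_L$ converges uniformly near $(\beta,z)=0$. By the claim, its limit has the same Taylor coefficients as $\mathfrak q$. ∎

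## 5. From a contour equation to strings

**Lemma 7.** There is an absolute constant $\delta>0$ with the following property. Let $\alpha,\gamma$ be holomorphic and bounded by $\delta$ on $|\operatorname{Im}x|>\frac14$, and let $w=e^{-b}\le\delta$. Assume:

1. The function $\Lambda=e^{\gamma-\gamma^{[-2]}}+w\,e^{\alpha-\alpha^{[2]}}$ extends from $\frac14<|\operatorname{Im}x|<\frac74$ to a bounded holomorphic function on $|\operatorname{Im}x|<\frac74$.
2. The function $\phi=\gamma-\alpha$ satisfies $\phi^{[n]}-\phi^{[-n]}=a_n*\nu$ on $\mathbb R$ for all $n\ge1$. Here $\nu$ is a complex measure whose variation on unit intervals is bounded.

Then (1), with $d=-s*\nu$, has a complex solution $v$ such that $\|\operatorname{Im}v_n\|\le2\|\operatorname{Im}d\|$ and
$$\log\Lambda=s*\ell(v_1)-\tfrac b2+s*a_1*\nu\quad\text{on }\mathbb R. \tag{13}$$
Assumption 1 alone implies $\Lambda=1+O(\delta)$ on $|\operatorname{Im}x|\le\frac32$. All of this also holds for the mirror form $\Lambda=e^{\alpha-\alpha^{[2]}}+w\,e^{\gamma-\gamma^{[-2]}}$.

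*Proof.* Put
$$F=e^{\alpha^{[1]}+\gamma^{[-1]}},\qquad \Lambda_n=e^{-\alpha^{[n+1]}-\gamma^{[-n-1]}}\sum_{k=0}^nw^kF^{[n-2k]},$$
so that $\Lambda_0=1$ and $\Lambda_1=\Lambda$.

Each $\Lambda_n$ extends to a bounded holomorphic function on $|\operatorname{Im}x|\le\frac32$. To see this for $n\ge1$, consider a band $|\operatorname{Im}x-j|\le\frac14$ with $j\in\{0,\pm1\}$. The prefactor is holomorphic there. If $n+j$ is even, so is every summand. If $n+j$ is odd, only the summands $k=(n+j-1)/2$ and $k+1$ are undefined. Both occur in the sum, and together they equal
$$w^k\big(\Lambda\, e^{\alpha^{[2]}+\gamma^{[-2]}}\big)^{[-j]},$$
which is bounded and holomorphic on the band.

On the lines $\operatorname{Im}x=\pm\frac32$ we have $\Lambda_n=1+O(\delta)$, uniformly in $n$. By Phragmén–Lindelöf the same holds between them. So $\log\Lambda_n$ is holomorphic and $O(\delta)$ there.

Apply the identity
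$$\Big(\sum_0^nt_k\Big)\Big(\sum_1^{n+1}t_k\Big)-\Big(\sum_0^{n+1}t_k\Big)\Big(\sum_1^nt_k\Big)=t_0t_{n+1}$$
to $t_k=w^kF^{[n+1-2k]}$ near $\operatorname{Im}x=\frac12$, and continue analytically to $\mathbb R$. The result is
$$\Lambda_n^{[1]}\Lambda_n^{[-1]}-\Lambda_{n+1}\Lambda_{n-1}=w^ne^{\phi^{[n]}-\phi^{[-n]}}=w^ne^{a_n*\nu}.$$
Define
$$v_n=nb-a_n*\nu+\log\Lambda_{n+1}+\log\Lambda_{n-1}.$$
Then $v_n-nb=O(\delta)$, and with principal logarithms
$$\ell(v_n)=nb-a_n*\nu+\log\Lambda_n^{[1]}+\log\Lambda_n^{[-1]}.$$
For $f$ bounded and holomorphic on $|\operatorname{Im}x|\le1$, the residue theorem gives $s*(f^{[1]}+f^{[-1]})=f$. Hence
$$s*\ell(v_n)=\tfrac12nb-s*a_n*\nu+\log\Lambda_n .$$
The case $n=1$ is (13). Together with $s*(a_{n-1}+a_{n+1})=a_n$, these relations give (1).

Since $|\operatorname{Im}\ell(v_n)|\le|\operatorname{Im}v_n|$, fact (4) gives the bound on the imaginary parts. For the mirror form, replace $(\alpha(x),\gamma(x))$ by $(\gamma(-x),\alpha(-x))$, reflect $\nu$, and reflect the conclusion back. ∎

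## 6. Proof of Theorem 1

Take $\rho$ so small that $C_1$ lies in $|\lambda|<\frac18$ and, if $\eta>0$, in $|\lambda|<\pi/(2\eta)$. Then take $\beta>0$ and $z_1=e^{-b}$ small. Outside $C_1$ and its periodic translates, put
$$g(\lambda)=\oint_{C_1}\mathrm{ct}(\lambda-\mu)f_1(\mu)\frac{d\mu}{2\pi i},\qquad \phi=i\beta\tilde J\,\mathrm{ct}.$$
Since $\theta_{11}'=\mathrm{ct}^{[2]}-\mathrm{ct}^{[-2]}$, equation (11) reads
$$y_1=z_1\exp\big(\phi^{[2]}-\phi+g^{[2]}-g^{[-2]}\big).$$

We apply Lemma 7 with $\gamma=-g$, $\alpha=-g-\phi$ and $w=z_1$, all of which are small. Then $\Lambda=(1+y_1)e^{g^{[-2]}-g}$. By Cauchy's formula, $f_1-g$ continues holomorphically inside $C_1$ as $\oint_{C_1}\mathrm{ct}(\mu-\lambda)f_1(\mu)\frac{d\mu}{2\pi i}$. With periodicity, or decay when $\eta=0$, this gives assumption 1.

The partial fraction expansion of $\mathrm{ct}$ gives assumption 2 with $\nu=\beta\nu_0$. This measure is real, so $v$ is real and equals $V(-\beta s*\nu_0,b)$.

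Finally, $d\log\xi=(\mathrm{ct}-\mathrm{ct}^{[2]})\,d\lambda$. So (12) says
$$\mathfrak p=(f_1-g)(0)+g(-2i)=\log\Lambda(0).$$
By (13), Theorem 1 holds for small $\beta$ and large $b$. By §2 it holds everywhere. ∎

## 7. Proof of Theorem 2

Fix $\rho$ small. Then take $\beta$, $z_1$ and $w=z_2/z_1=e^{-b}$ positive and small. This is an open set of parameters, and on it $\bar w=e^{-\bar b}=z_1z_2e^{-4\beta u}$ is also small.

**Step 0: notation.** The map $\xi\mapsto\lambda$ identifies the unit disc with the complement of $I$ in the Riemann sphere. Put
$$\omega=\xi+\xi^{-1}=2\xi-2iu\lambda,\qquad t=e^{\beta\omega}.$$
The boundary values on $I$ are $\omega(x\pm i0)=\pm\omega_0(x)$. Call a function *regular* if it is holomorphic in a full neighbourhood of $I$. The function $t+t^{-1}$ is regular, because $\omega^2=4-4u^2\lambda^2$.

Let $f$ be bounded and holomorphic in a neighbourhood of $I$ with $I$ removed. Define
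$$\mathcal Cf(\lambda)=\oint\frac{f(\mu)}{\lambda-\mu}\frac{d\mu}{2\pi i},$$
over a positive loop around $I$ that leaves $\lambda$ outside. Then $\mathcal Cf$ is holomorphic off $I$, vanishes at infinity, and is $O(\sup|f|)$. The difference $f-\mathcal Cf$ is regular. The operator $\mathcal C$ annihilates regular functions, and fixes functions that are holomorphic off $I$ and vanish at infinity. Shrinking the loop gives, on $\mathbb R$,
$$(\mathcal Cf)^{[n]}-(\mathcal Cf)^{[-n]}=a_n*\big(1_I\,[f(\cdot+i0)-f(\cdot-i0)]\big). \tag{14}$$
For such $f$, the mean $\langle f\rangle$ is taken over $\xi=e^{ik}$. In particular $\langle\mathcal Cf\rangle=0$.

**Step 1: shrinking the contours.** The contours $C_1,C_2$ are large clockwise ellipses, with $C_1$ far inside $C_2$. Put
$$g(\lambda)=\oint_{C_2}\frac{f_2(\mu)}{\lambda-\mu}\frac{d\mu}{2\pi i}\quad(\lambda\text{ inside }C_2),\qquad h(\lambda)=\oint_{C_1}\frac{f_1(\mu)}{\mu-\lambda}\frac{d\mu}{2\pi i}\quad(\lambda\text{ outside }C_1).$$
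Equations (11) become
$$y_1=q_0t,\qquad q_0=z_1e^{g^{[-2]}-g},\qquad y_2=z_2\,t\,e^{h^{[2]}-h}.$$
The first formula continues $f_1$ to the inside of $C_1$ minus $I$, so $h=\mathcal Cf_1$. The last formula then continues $f_2$ to the inside of $C_2$ minus $I\cup(I-2i)$. By Cauchy's formula,
$$f_2=g+h_1+h_2^{[2]},\qquad h_1=\mathcal Cf_2,\qquad h_2=\mathcal C\big(f_2^{[-2]}\big). \tag{15}$$
All these functions are $O(z_1)$. The function $h_1+h_2^{[2]}$ is holomorphic for $|\xi|\le\rho^2$ and vanishes at $\xi=0$. So (12) gives
$$\mathfrak p=\langle f_1+g\rangle. \tag{16}$$

Write $y=y_2$ and $\tilde y=y_2^{[-2]}$. Since $f_1-h$ is regular, near $I$ we have
$$y=\frac{q_1t}{1+q_0t},\qquad \tilde y=q_2(1+q_0t),$$
with $q_1,q_2$ regular and small. The function $q_3=\exp(-g^{[-2]}-h_1^{[-2]}-h_2^{[2]})$ is also regular. By (15),
$$e^{h_2-h_2^{[2]}}=q_3(1+\tilde y),\qquad z_1e^{h_1-h_1^{[-2]}}=q_3q_0(1+y). \tag{17}$$

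**Step 2: the two families of strings.** Put
$$(\alpha,\gamma)=(h_2-h,\ h_1),\qquad (\bar\alpha,\bar\gamma)=(h_2,\ h+h_1-2\beta\xi),$$
$$\Lambda=e^{\gamma-\gamma^{[-2]}}+we^{\alpha-\alpha^{[2]}},\qquad \bar\Lambda=e^{\bar\alpha-\bar\alpha^{[2]}}+\bar we^{\bar\gamma-\bar\gamma^{[-2]}}.$$
We have $\bar w\,e^{-2\beta(\xi-\xi^{[-2]})}=z_1z_2\,t^{[-2]}/t$ and $y\tilde y=q_1q_2t$. Using (17),
$$z_1\Lambda=q_3\big[q_0(1+y)+t^{-1}y(1+\tilde y)\big]=q_3\,[\,q_0+q_1+q_1q_2\,],$$
$$\bar\Lambda=q_3\big[1+\tilde y+q_0t^{-1}\tilde y(1+y)\big]=q_3\big[1+q_2(1+q_0t)(1+q_0t^{-1})+q_0q_1q_2\big].$$
Both right sides are regular. So both pairs satisfy assumption 1 of Lemma 7, the second in mirror form. In particular $\Lambda$ and $\bar\Lambda$ are close to $1$. Define
$$\chi=\log z_1+\log\Lambda-\log\bar\Lambda,\qquad f_0=\log(1+te^\chi).$$

**Step 3: identifying the sources.** Multiplying out the formulas of Step 2 gives
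$$\bar\Lambda+z_1t\Lambda=q_3\,(1+q_0t)(1+y)\big(1+q_2(1+q_0t^{-1})\big).$$
Put $f_\pm=\log\big(1+q_2(1+q_0t^{\pm1})\big)$. Then $f_+=f_2^{[-2]}$, so $\mathcal Cf_+=h_2$. The sum $f_++f_-$ is regular, so $\mathcal Cf_-=-h_2$. Taking logarithms and using (15) and (17),
$$\log\bar\Lambda+f_0=f_1+g+h_1+h_2+f_--f_+ . \tag{18}$$
Apply $\mathcal C$ to (18). This gives $\mathcal Cf_0=h+h_1-h_2$, that is,
$$\gamma-\alpha=\mathcal Cf_0,\qquad \bar\gamma-\bar\alpha=\mathcal C(f_0-2\beta\xi).$$
The jump of $f_0$ across $I$ is $R(\chi)$, and the jump of $2\xi$ is $2\omega_0$. By (14), assumption 2 holds with $\nu=R(\chi)$ and $\bar\nu=R(\chi)-2\beta\omega_0$.

Lemma 7 now gives solutions $v,\bar v$ of (1), with sources $-s*\nu$ and $-s*\bar\nu$. Subtract the two versions of (13) and use $\log z_1-b/2+\bar b/2=2\beta u$. We obtain
$$\chi=\beta G+s*\big(\ell(v_1)-\ell(\bar v_1)\big).$$
The bound on imaginary parts in Lemma 7 gives $\|\operatorname{Im}\chi\|\le\|\operatorname{Im}R(\chi)\|$. Since $e^\chi=O(z_1)$, we also have $\|\operatorname{Im}R(\chi)\|\le\frac12\|\operatorname{Im}\chi\|$. So $\chi$ is real, and then $v$ and $\bar v$ are real. As $\bar\nu=-R(-\chi)$, they form the unique solution of (2).

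**Step 4: the pressure.** The substitution $k\mapsto\pi-k$ fixes regular functions and exchanges $t$ with $t^{-1}$. Hence $\langle f_+\rangle=\langle f_-\rangle$. By (16) and (18), $\mathfrak p=\langle f_0+\log\bar\Lambda\rangle$. By (13),
$$p=-\beta u+\big\langle\ell(\chi+2\beta\cos k)+s*\ell(\bar v_1)-s*a_1*R(-\chi)\big\rangle .$$
In the first term use $\ell(a)=a+\ell(-a)$ and the equation for $\chi$. For the last term, $\varpi$ is the density of $\sin k/u$, so
$$-\langle s*a_1*R(-\chi)\rangle=-\int_I(s*a_1*\varpi)\,R(-\chi)\,dx=\big\langle(\varrho-1)\,\ell(-\chi-2\beta\cos k)\big\rangle .$$
This proves (3) on an open set of parameters, and hence everywhere by §2. ∎

## 8. Low temperature: proof of Theorem 3

### 8.1 The central charge

**Lemma 8.** Let $\nu\ne0$ be an even, finite, positive measure with compact support, such that $s*\nu$ is nonincreasing in $|x|$. Put $D=\beta\,s*\nu$, $v=V(-D,0)$ and $\ell_n=\ell(v_n)$. As $\beta\to\infty$, $D\ell_1\to0$ boundedly and pointwise, and $\int_{\mathbb R}D\ell_1\to2\pi/3$.

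*Proof.* By Proposition 4, each $v_n$ is even and nondecreasing in $|x|$. It is smooth by (1). Uniqueness applied to the limits at infinity gives $v_n(\infty)=\log n(n+2)$.

The shifted sequence $(v_{n+1})_{n\ge1}$ equals $V(s*\ell_1,0)$. Comparing both sequences with (6) gives
$$2\log n\le\ell_n\le2\log(n+1). \tag{19}$$
In particular $\ell_1\le e^{v_1}\le3e^{-D}$, which proves the first assertion.

By (5), each $v_n$ decreases with $\beta$. The limit of the shifted sequence solves (1) with $d=0$. Hence $\ell_n\to2\log n$ pointwise.

Define
$$\Phi(v)=\int_{-\infty}^v\big(\ell(t)-t\ell'(t)\big)dt,\qquad B(f,g)=\int_0^\infty\big[(s*f)'g-(s*f)g'\big]dx .$$
Then $\Phi(\infty)=\pi^2/3$ and $\Phi(v_n)'=v_n'\ell_n-v_n\ell_n'$. Insert (1), integrate over $x>0$, and sum over $n\le N$:
$$\sum_{n\le N}\big[\Phi(v_n(\infty))-\Phi(v_n(0))\big]=-2\int_0^\infty D'\ell_1-D(0)\ell_1(0)+\sum_{n<N}\big[B(\ell_n,\ell_{n+1})+B(\ell_{n+1},\ell_n)\big]+B(\ell_{N+1},\ell_N).$$
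As $\beta\to\infty$, the left side telescopes to $\Phi(\log N(N+2))$.

Write $B(f,g)+B(g,f)$ as a double integral with kernel $s(x-y)$. The part with $x,y>0$ cancels by symmetry. For $f=\ell_n$ and $g=\ell_{n+1}$, the rest is at most
$$C_n\int_0^\infty e^{-\pi x/2}(\ell_n'+\ell_{n+1}')\,dx .$$
This tends to zero, as one sees by integrating by parts, because $\ell_n$ and $\ell_{n+1}$ converge boundedly to constants.

By (19), the variations of $\ell_N$ and $\ell_{N+1}$ on $x>0$ are at most $2/N$. So $B(\ell_{N+1},\ell_N)=O(N^{-1}\log N)$, uniformly in $\beta$. Letting $\beta\to\infty$ and then $N\to\infty$ gives $-2\int_0^\infty D'\ell_1\to\pi^2/3$.

Finally, $-D'/D$ is bounded, independent of $\beta$, and tends to $\pi/2$ at $+\infty$. Bounded intervals contribute nothing in the limit. Hence $\int_0^\infty D\ell_1\to\pi/3$. ∎

Take $\nu=2\pi J\delta_0$. Then $(s*\ell_1)(0)=(1+o(1))/(3\beta J)$, and Theorem 1 gives part (a).

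### 8.2 The Hubbard chain

Let $F$ be $\omega$ or $1/\omega$ on the upper half-plane, and let $x$ be interior to $I$. Move the principal value integral of $F(y)/\sinh\frac\pi2(y-x)$ from $\mathbb R$ to $\mathbb R+i$, and take imaginary parts:
$$2\operatorname{Re}F(x)-4\big(s*\operatorname{Re}F^{[1]}\big)(x)=\int_{|y|>1/u}\frac{\operatorname{Im}F(y)}{\sinh\frac\pi2(y-x)}\,dy .$$
For real $y\notin I$ we have $\omega(y)=-2i\operatorname{sgn}(y)\sqrt{u^2y^2-1}$.

For $F=1/\omega$ the right side is positive, and $\operatorname{Re}F^{[1]}=a_1*(1_I/\omega_0)$. Hence $2\,s*a_1*\varpi<\varpi$ in the interior of $I$, which gives $\varrho>0$.

For $F=\omega$ we have $\operatorname{Re}F^{[1]}=2u+a_1*\omega_0$. The identity becomes
$$G(x)-\omega_0(x)=\int_{1/u}^\infty\sqrt{u^2y^2-1}\,\Big[\frac1{\sinh\frac\pi2(y-x)}+\frac1{\sinh\frac\pi2(y+x)}\Big]dy .$$
Since $1/\sinh$ is convex on $(0,\infty)$,
$$m_c:=\min_I(G-\omega_0)=G(0)-2=\frac8U\int_1^\infty\frac{\sqrt{y^2-1}}{\sinh(2\pi y/U)}\,dy>0 .$$

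Now take $b=0$ and $\bar b=2\beta m$ with $m\ge0$. Put $r=\|R(-\chi)\|$. Since $R\ge0$, equations (5) and (6) give
$$0\le s*\ell(v_1)\le\log2,\qquad \beta m\le s*\ell(\bar v_1)\le\beta m+\log2+r/2 .$$
Hence
$$\beta(G-m)-\log2-r/2\ \le\ \chi\ \le\ \beta(G-m)+\log2. \tag{20}$$

Suppose $m\le m_c$. On $I$ we have $R(-\chi)\le\ell(\beta\omega_0-\chi)$, and off $I$ we have $R=0$. So (20) gives $r\le2\log2+r/2$, that is, $r\le4\log2$. Using (20) again,
$$r\le8e^{\beta(m-m_c)},\qquad \ell(-\chi-2\beta\cos k)\le8e^{\beta(m-m_c)}. \tag{21}$$
By (3), $p/\beta\to-e_{\rm LW}$.

Suppose $m>m_c$. The upper bound in (20) shows that $-\chi-2\beta\cos k\ge c\beta-\log 2$ on a fixed neighbourhood of $k=\pi$, for some $c>0$. Since $\varrho>0$, formula (3) gives $\lim p/\beta>-e_{\rm LW}$.

The entropy per site is bounded, so $\lim p/\beta=\max_n[m(1-n)-\mathcal E(n)]$. The function $\mathcal E$ is convex and symmetric about $n=1$. We have shown that the maximum equals $-\mathcal E(1)$ exactly when $m\le m_c$. Therefore $\mathcal E'(1\pm)=\pm m_c$, which is part (c).

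For part (b) take $m=0$. By (21), $R(\chi)=2\beta\omega_0+O(e^{-\beta m_c})$. By (5) and (3),
$$p=-\beta e_{\rm LW}+\int_{\mathbb R}(s*\varpi)\,\ell_1\,dx+O(e^{-\beta m_c}),$$
where $\ell_1$ is the function of Lemma 8 for $\nu=2\omega_0$. As $|x|\to\infty$,
$$\frac{s*\varpi}{s*2\omega_0}\longrightarrow\frac{\int e^{\pi y/2}\varpi(y)\,dy}{\int e^{\pi y/2}\,2\omega_0(y)\,dy}=\frac{I_0(2\pi/U)}{8I_1(2\pi/U)}=\frac1{4v_s}.$$
By Lemma 8 the integral equals $(1+o(1))\,\pi/(6v_s\beta)$. This proves (b). ∎
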